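# The contact Yamabe invariant of every closed contact three-manifold equals that of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed cooriented contact three-manifold carries CR structures whose CR Yamabe constant equals that of the standard sphere and is not attained. Such structures are $C^0$-dense. This computes the contact Yamabe invariant in dimension three and shows that positive Webster curvature is unobstructed. We also show that every smooth function is a Webster curvature, and that every real number up to the spherical value is a CR Yamabe constant.

## 1. Introduction

Let $(M,\xi)$ be a closed connected cooriented contact three-manifold with contact form $\theta$. Let $\mathcal J$ be the set of compatible CR structures, that is, smooth complex structures $J$ on $\xi$ such that $d\theta(\cdot,J\cdot)$ is positive definite. Write $R=R_{J,\theta}$ for the Webster curvature and $\nabla$ for the horizontal gradient. Integrals are taken against $\theta\wedge d\theta$. For real $u$ in the Folland–Stein space $S^{1,2}$, put
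$$D_J(u)=4\int|\nabla u|_J^2,\qquad E_J(u)=D_J(u)+\int Ru^2,\qquad Y(J)=\inf_{u\ne0}\frac{E_J(u)}{\|u\|_4^2}.$$
Since $R_{J,u^2\theta}\,u^3=-4\Delta_bu+R_{J,\theta}u$, the CR Yamabe constant $Y(J)$ does not depend on $\theta$. Jerison and Lee [JL1] proved that $Y(J)\le Y_*$, the value for the standard sphere, and that the infimum is attained if $Y(J)<Y_*$.

The *contact Yamabe invariant*, introduced by Wu [Wu] and studied by Dietrich [D], is
$$\sigma_c(M,\xi)=\sup_{J\in\mathcal J}Y(J).$$
It is the analogue of the smooth Yamabe invariant, and it is positive exactly when $(M,\xi)$ admits positive Webster curvature. The basic problems are to decide when it is positive and to compute it.

**Previous results.** To my knowledge the best results are the following.

- Chern and Hamilton [CH] showed that every $(M,\xi)$ admits Webster curvature that is either positive or a nonpositive constant, without determining the sign.
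- Positivity is known for special families, such as certain homogeneous ones [P], and is preserved by connected sums [CCH, D].
- Dietrich [D] proved that $\sigma_c$ does not decrease under handle attachment. He also proved a connected sum inequality, and a nonpositive lower bound for certain circle bundles over surfaces of positive genus.
- Cheng, Malchiodi and Yang [CMY2] proved that on Rossi spheres close to the standard sphere, $Y=Y_*$ and the infimum is not attained.
- Sung and Takeuchi [ST] raised the question whether $Y$ can take different signs on a fixed contact manifold. Legendre, Scarpa and Tønnesen-Friedman [LST] recently showed that it can on certain toric contact manifolds of Reeb type.

**New results.** The following hold for every $(M,\xi)$, tight or overtwisted. Fix any $J_0\in\mathcal J$ and any $C^0$-neighbourhood $\mathcal U\subset\mathcal J$ of $J_0$.

**Theorem 1.** *The set $\mathcal U$ contains a nonempty $C^2$-open set of structures $J$ such that*
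$$E_J(u)>Y_*\|u\|_4^2\qquad\text{for all }u\in S^{1,2}\setminus\{0\}.\tag{1}$$
*For these structures $Y(J)=Y_*$ and the infimum is not attained. In particular*
$$\sigma_c(M,\xi)=Y_*,$$
*and the supremum defining $\sigma_c$ is attained.*

**Theorem 2.** *Let $f\in C^\infty(M)$.*

*(a) For every contact form $\theta$ and every $\sigma>0$ there is $J\in\mathcal U$ with $|R_{J,\theta}-f|<\sigma$. In particular, every contact form has a compatible CR structure of positive Webster curvature.*

*(b) There are $J\in\mathcal U$ and a contact form $\theta'$ for $\xi$ with $R_{J,\theta'}=f$.*

*(c) $Y(\mathcal U)=(-\infty,Y_*]$.*

The structures in Theorem 1 are not embeddable, since embeddable structures have minimizers [CMY1, T].

**Method.** The key idea comes from [CMY2]. Deforming the spherical structure does not change the Sobolev quotient of an extremal to first order, and the Rossi direction raises it to second order (see also [ACMY]). If the errors are quadratic uniformly in the scale of the extremal, nondegeneracy of the extremals gives (1).

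We construct a compactly supported substitute for the Rossi deformation. We place a copy of amplitude $\varepsilon$ at each point of a fine net, in the spirit of Lohkamp's Riemannian constructions [Lo]. A bubble of scale $r$, measured in units of the net, then loses at most $C\varepsilon^2r^2$. Its tail meets many copies and gains an arbitrarily large multiple of $\varepsilon^2r^2$, because its squared $L^2$ norm diverges logarithmically. This is the logarithm of the four-dimensional Brezis–Nirenberg problem.

## 2. The local model

### 2.1. Known facts

On the Heisenberg group $\mathbb H=\mathbb C\times\mathbb R$ let
$$\theta_{\mathbb H}=dt+iz\,d\bar z-i\bar z\,dz,\qquad Z=\tfrac1{\sqrt2}(\partial_z+i\bar z\partial_t),\qquad T=\partial_t.$$
These are left invariant, and $[Z,\bar Z]=-iT$. Dilations are written $\delta\cdot(z,t)=(\delta z,\delta^2t)$. Let $|x|$ be the Carnot–Carathéodory distance from $0$ and let $B_s=\{|x|<s\}$, which has volume $cs^4$. The symbol $\nabla^k$ stands for all words of length $k$ in $Z,\bar Z$. For real $v$ put $\|v\|^2=8\int|Zv|^2$, the flat version of $D_J(v)$.

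A *bubble* with centre $x_1$ and scale $r$ is a real multiple of the left translate by $x_1$ of
$$r\,\big|t+i|z|^2+ir^2\big|^{-1}.$$
We use three published results.

- **Sharp inequality and stability** [JL2, Loi]. There is $c>0$ such that, for all $v$ in the $\|\cdot\|$-completion of $C_c^\infty(\mathbb H)$,
$$\|v\|^2-Y_*\|v\|_4^2\ \ge\ c\inf_{U\text{ bubble}}\|v-U\|^2.\tag{2}$$
The left side vanishes exactly on bubbles.
- **Poincaré inequality** [J]. The $L^2$ Poincaré inequality for the horizontal gradient holds on $B_s$.
- **Regularity** [JL1, §5]. On $M$, a nonzero weak solution $u\ge0$ in $S^{1,2}$ of $-4\Delta_bu+Ru=fu^3$, with $f$ smooth, is smooth and positive.

The function $\zeta=t+i|z|^2+ir^2$ satisfies $Z\bar\zeta=0$ and $Z^2\zeta=0$. Hence every nonzero bubble satisfies $Z^2(U^{-2})=0$. This says $UZ^2U=3(ZU)^2$, or
$$Z^2(U^2)=8(ZU)^2.\tag{3}$$

### 2.2. Curvature

Consider any $(J,\theta)$, with Reeb field $T$. A *unit frame* is a local $(1,0)$ field $W$ with $d\theta(W,\bar W)=i$. Write
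$$[W,\bar W]=-iT+mW-\bar m\bar W,\qquad [T,W]\equiv inW \pmod{\bar W}.$$
Then $n$ is real and $m=\operatorname{div}\bar W$. The structure equation $d\theta^1=\theta^1\wedge\omega+A^1_{\bar1}\,\theta\wedge\theta^{\bar1}$ gives $\omega(\bar W)=-m$, $\omega(W)=\bar m$ and $\omega(T)=in$. Therefore
$$R=d\omega(W,\bar W)=-Wm-\bar W\bar m-2|m|^2-n=-2\operatorname{Re}\operatorname{div}(mW)-n.\tag{4}$$

A compatible structure on an open subset of $\mathbb H$ has a unique unit frame
$$Z_b=aZ+b\bar Z,\qquad a=\sqrt{1+|b|^2}.$$
We call the complex function $b$ its *coefficient*. If a change of chart preserves $\theta_{\mathbb H}$ and carries $Z$ to $\alpha Z+\gamma\bar Z$, then $|\alpha|^2-|\gamma|^2=1$ and the coefficient becomes
$$b'=(a\gamma+b\bar\alpha)\,\bar A/|A|,\qquad A=a\alpha+b\bar\gamma.\tag{5}$$

For $Z_b$ we have $m=Z\bar b+\bar Za$. Using $Z=aZ_b-b\bar Z_b$, we also get $in=aTa-\bar bTb$, so $n=-\operatorname{Im}(\bar bTb)$. For $|b|\le1$, formula (4) therefore gives
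$$R_b=\ell(b)+S(b),\qquad \ell(b)=-2\operatorname{Re}(\bar Z^2b),\qquad |S(b)|\le C\big(|b||\nabla^2b|+|\nabla b|^2\big).\tag{6}$$
For compactly supported $b$ it gives the exact identity
$$\int R_b=I(b):=\int\operatorname{Im}(\bar b\,Tb).\tag{7}$$
Finally, for real $v$,
$$8\int|Z_bv|^2=\|v\|^2+G(v,v),\qquad G(v,v)=16\int\Big(|b|^2|Zv|^2+a\operatorname{Re}\big(\bar b(Zv)^2\big)\Big).\tag{8}$$

### 2.3. Compactly supported deformations

**Lemma 3.** *There are $\beta_\pm\in C_c^\infty(B_1,\mathbb C)$ with $\ell(\beta_\pm)=0$ and $I(\beta_\pm)=\pm1$.*

*Proof.* Put $\tau=iT=[\bar Z,Z]$ and $N=Z\bar Z$. Then
$$\bar ZN=(N+\tau)\bar Z,\qquad Z^2\bar Z^2=N(N-\tau),\qquad \bar Z^2Z^2=(N+\tau)(N+2\tau).\tag{9}$$
For a complex Schwartz function $g$ define
$$\beta[g]=(N-2\tau)(N-3\tau)g-Z^4\bar g.$$
By (9), $\bar Z^2\beta[g]=Z^2\bar Z^4g-\bar Z^2Z^4\bar g$, which is purely imaginary. Thus $\ell(\beta[g])=0$.

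Take $0\ne\phi\in C_c^\infty(0,\infty)$ and let $F=\int\phi(\nu)e^{i\nu t-\nu|z|^2}d\nu$. This is a Schwartz function with $\bar ZF=0$, so $\bar ZZ^kF=k\tau Z^{k-1}F$. By Plancherel in $t$, the form $I$ is positive on nonzero functions with positive $t$-spectrum, and additive on functions with disjoint spectra. Also $I(\bar b)=-I(b)$.

First, $\beta[F]=6\tau^2F$, so $I(\beta[F])>0$. Next put $F_1=2\tau^2F$. Then
$$\beta[Z^4F]=Z^4F_1-12\tau^2\bar F_1.$$
Since $\bar Z^4Z^4F_1=24\tau^4F_1$, integration by parts gives $I(Z^4F_1)=24I(\tau^2F_1)$. Hence
$$I(\beta[Z^4F])=(24-144)\,I(\tau^2F_1)<0.$$
By density in the Schwartz space, both signs occur for compactly supported $g$. Now dilate and multiply by a real constant. ∎

## 3. The global construction

Fix $\theta$ and $J_0$. There are $r_0>0$ and charts $\psi_p:B_{r_0}\to M$, for $p\in M$, such that $\psi_p(0)=p$, $\psi_p^*\theta=\theta_{\mathbb H}$, and the coefficient of $J_0$ vanishes at $0$. They and their inverses can be taken with all derivatives bounded uniformly in $p$. To obtain them, compose finitely many Darboux charts with left translations and with automorphisms $(z,t)\mapsto(Az,t)$, where $A\in SL_2(\mathbb R)$.

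For small $\varepsilon>0$ put
$$\delta=\varepsilon^5,\qquad L=\varepsilon^{-2},\qquad \Psi_p(x)=\psi_p(\delta\cdot x).$$
**In Sections 3 and 4 we use the contact form $\delta^{-2}\theta$.** It pulls back to $\theta_{\mathbb H}$ under $\Psi_p$, and the rescaling does not affect (1). Let $d$ be the Carnot–Carathéodory distance of $(J_0,\delta^{-2}\theta)$, and let $D_0=D_{J_0}$. Constants are independent of $\varepsilon$.

In the chart $\Psi_p$, the coefficient $c_p$ of $J_0$ satisfies
$$|\nabla^kc_p|\le C\varepsilon^3\quad\text{on }B_{6L},\qquad k=0,1,2.\tag{10}$$

For every $\sigma>0$ we have the Aubin-type inequality
$$(Y_*-\sigma)\|u\|_4^2\le D_0(u)+C_\sigma\delta^2\|u\|_2^2.\tag{11}$$
To prove it, take a fixed partition $\sum\chi_j^2=1$ subordinate to charts in which the coefficient of $J_0$ is small. Apply (2) to each $\chi_ju$. Then use $\|u\|_4^2\le\sum\|\chi_ju\|_4^2$ and the localization identity
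$$\sum_jD_J(\chi_ju)=D_J(u)+4\int\sum_j|\nabla\chi_j|_J^2\,u^2.\tag{12}$$

Given constants $C_0,\kappa>0$, call $J$ *$\varepsilon$-admissible* if it has the following two properties.

**(A)** In every chart $\Psi_p$, its coefficient satisfies $|\nabla^kb|\le C_0\varepsilon$ for $k=0,1,2$, and $|\ell(b)|\le C_0\varepsilon^3$, on $B_{5L}$.

**(B)** For all $\varphi\in S^{1,2}$,
$$\int R\varphi^2\ge\kappa\varepsilon^2\int\varphi^2-C_0\varepsilon^2D_0(\varphi).$$

By (A) and (6), an admissible structure satisfies $|J-J_0|\le C\varepsilon$ and $|R|\le C\varepsilon^2$ on $M$.

**Lemma 4.** *There are $C_0,\kappa>0$ such that, for all small $\varepsilon$, the $\varepsilon$-admissible structures contain a nonempty $C^2$-open set.*

*Proof.* Let $\{p_j\}$ be a maximal $4$-separated set for $d$. By (10), the sets $\Psi_{p_j}(B_1)$ are disjoint and the sets $\Psi_{p_j}(B_5)$ cover $M$. Comparing volumes shows that this cover has bounded multiplicity. Let $J$ have coefficient $b_j=c_{p_j}+\varepsilon\beta_+$ on $\Psi_{p_j}(B_1)$, and let $J=J_0$ elsewhere.

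We check (A). Outside the modified sets it follows from (10). Suppose $\Psi_{p_j}(B_1)$ meets $\Psi_p(B_{5L})$. In the chart $\Psi_p$, write the field $Z$ of the chart $\Psi_{p_j}$ as $Z^{(j)}=\alpha Z+\gamma\bar Z$.

The functions $\alpha,\gamma$ are dilates of uniformly smooth functions, so their first and second derivatives are $O(\delta)$. On the modified set both flat structures are $O(\varepsilon^3)$-close to $J_0$, so $\gamma=O(\varepsilon^3)$. By (5), $b=\bar\alpha^2b_j+O(\varepsilon^3)$, together with two derivatives. Consequently
$$\bar Z^2b=(\bar Z^{(j)})^2b_j+O(\varepsilon^3).$$
Since $\ell(\beta_+)=0$, property (A) follows.

We check (B). Up to an error $O(\varepsilon^3)$, the curvature equals $V=R_{\varepsilon\beta_+}$ on each modified set and vanishes elsewhere. By (6) and (7), $|V|\le C\varepsilon^2$ and $\int V=\varepsilon^2$. If $\varphi_0$ is the mean of $\varphi$ on $B_5$, the Young and Poincaré inequalities give
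$$\int_{B_5}V\varphi^2\ge\tfrac12\varepsilon^2\varphi_0^2-C\varepsilon^2\int_{B_5}(\varphi-\varphi_0)^2\ge c\varepsilon^2\int_{B_5}\varphi^2-C\varepsilon^2\int_{B_5}|\nabla\varphi|^2.$$
Summing over $j$ gives (B).

After doubling $C_0$ and halving $\kappa$, both properties persist on a $C^2$-neighbourhood of $J$. ∎

We also need charts adapted to $J$ at a given point.

**Lemma 5.** *Let $J$ be $\varepsilon$-admissible, with $\varepsilon$ small, and let $p\in M$. There are a chart $\Psi:B_{4L}\to M$ with $\Psi(0)=p$ and $\Psi^*(\delta^{-2}\theta)=\theta_{\mathbb H}$, and a function $b\in C_c^\infty(B_{4L})$ equal to the coefficient of $J$ on $B_{3L}$, such that*
$$|\nabla^kb|\le C\varepsilon\min(1,|x|)^{2-k}\qquad(k=0,1,2),\tag{13}$$
$$\int_{|x|\ge1}|\ell(b)|\,|x|^{-4}\le C\varepsilon^2.\tag{14}$$

*Proof.* Let $b^0$ be the coefficient of $J$ in $\Psi_p$. Fix a cutoff $\chi_0(z)$ supported in $|z|<1$ and equal to $1$ near $0$. For $s\in\mathbb C^3$ let
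$$h=2\chi_0(z)\operatorname{Re}(s_1z^2+s_2z^3+s_3z^2\bar z),\qquad X=hT+i(\bar Zh)Z-i(Zh)\bar Z.$$
The time-one map $\Phi_s$ of $X$ preserves $\theta_{\mathbb H}$, commutes with $t$-translations, fixes $0$, and is the identity for $|z|\ge1$. Write $\Phi_s^*Z=\alpha Z+\gamma\bar Z$. The functions $\alpha,\gamma$ depend only on $(s,z)$ and are smooth. Since
$$[X,Z]=-i(Z\bar Zh)Z+i(Z^2h)\bar Z,$$
we have $\gamma=i(s_1+3s_2z+s_3\bar z)+O(|s|^2)$ near $z=0$, together with derivatives.

Let $b$ be the coefficient in the chart $\Psi=\Psi_p\circ\Phi_s$. By (5), the triple $(b,Zb,\bar Zb)(0)$ is a fixed smooth function of $s$ and $(b^0,Zb^0,\bar Zb^0)(0)$. This function vanishes at the origin, where its $s$-derivative is the isomorphism $s\mapsto i(s_1,3s_2/\sqrt2,s_3/\sqrt2)$. The implicit function theorem gives $s=O(\varepsilon)$ with $b(0)=0$ and $\nabla b(0)=0$.

By (5), $|\nabla^kb|\le C\varepsilon$ on $B_{4L}$ for $k\le2$. Integration along horizontal geodesics gives (13).

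For $|z|\le1$ we have $\ell(b)=R-S(b)=O(\varepsilon^2)$. For $|z|>1$ we have $b=b^0$, so $\ell(b)=O(\varepsilon^3)$. Cutting $b$ off between $B_{3L}$ and $B_{4L}$ preserves all these bounds, because the new terms in $\ell(b)$ are $O(\varepsilon/L)=O(\varepsilon^3)$.

The function $|x|^{-4}$ is integrable on $\{|z|\le1,\ |x|\ge1\}$, being bounded there by $C/(1+t^2)$. So the integral in (14) is at most $C\varepsilon^2+C\varepsilon^3\log L\le C\varepsilon^2$. ∎

## 4. Proof of Theorem 1

By Lemma 4 and the bound $Y\le Y_*$, it suffices to prove (1) for all $\varepsilon$-admissible $J$ when $\varepsilon$ is small.

Suppose this fails. Then along a sequence $\varepsilon\to0$ there are admissible $J$ and functions $u\ge0$ with
$$\|u\|_4=1,\qquad E_J(u)\le Y_*.$$
We pass to subsequences freely.

### Step 1. Concentration

Admissibility gives
$$(1-C\varepsilon)D_0(u)+\kappa\varepsilon^2\|u\|_2^2\le Y_*.$$
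In particular $\delta\|u\|_2\to0$. Comparing with (11), we obtain
$$D_0(u)\to Y_*,\qquad \varepsilon\|u\|_2\to0.\tag{15}$$

We now use P.-L. Lions' concentration argument. Let $\nu$ and $\mu$ be weak limits on $M$ of the measures with densities $u^4$ and $4|\nabla u|_{J_0}^2$. Their masses are $1$ and $Y_*$. Applying (11) to $\phi u$, for a fixed smooth function $\phi$, gives
$$Y_*\Big(\int\phi^4d\nu\Big)^{1/2}\le\int\phi^2d\mu.$$
Hence $Y_*\nu(A)^{1/2}\le\mu(A)$ for every Borel set $A$. Adding this inequality for $A$ and its complement forces $\nu(A)\in\{0,1\}$. So $\nu$ is a point mass at some $q$, and $\mu=Y_*\nu$.

Choose $\phi$ equal to $1$ near $q$ and supported in $\psi_q(B_{r_0/4})$. The coefficient of $J_0$ vanishes at $q$, so $v_0=(\phi u)\circ\Psi_q$ satisfies $\|v_0\|_4\to1$ and $\|v_0\|^2\to Y_*$. By (2), $v_0$ is $o(1)$-close in $L^4$ to a bubble. Let $x_0$ be its centre and $\rho$ its scale.

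On the ball of radius $\rho$ about $x_0$, Hölder's inequality shows that the $L^2$ norm of $v_0$ is at least $(c-o(1))\rho$. Thus $\varepsilon\rho\to0$ by (15). Since the mass concentrates at $q$, we have $\delta|x_0|\to0$, and the point $p=\Psi_q(x_0)$ is defined. The chart $\Psi_q$ distorts horizontal lengths by a bounded factor, so
$$\Big\|\Big(u-\frac{C\rho}{(\rho+d(p,\cdot))^2}\Big)_+\Big\|_4\to0,\qquad \int_{d(p,\cdot)>L/2}u^4\to0.\tag{16}$$

### Step 2. Decomposition

Use the chart of Lemma 5 at $p$ to identify $B_{4L}$ with a subset of $M$. There $d(p,x)=(1+O(\varepsilon))|x|$.

Choose cutoffs with $\chi^2+\hat\chi^2=1$, where $\chi=1$ on $B_L$, $\chi$ is supported in $B_{2L}$, and both gradients are $O(1/L)$. Put
$$v=\chi u,\qquad \hat u=\hat\chi u,$$
and regard $v$ as a function on $\mathbb H$. By (12), (15) and (16), $\|v\|_4\to1$ and $\limsup\|v\|^2\le Y_*$. By (2) we can write $v=U+w$, with $U$ a bubble and
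$$\|v\|^2\ge Y_*\|v\|_4^2+c_1\|w\|^2,\qquad \|w\|\to0.\tag{17}$$

Let $U$ have centre $x_1$ and scale $r$. Since $\int U^3v\to1$, (16) gives
$$\int|U|^3\rho(\rho+|x|)^{-2}\ge c.$$
It follows that $r$ is comparable to $\rho$ and $|x_1|\le Cr$. Otherwise, after rescaling $\rho$ to $1$, a subsequence of $|U|^3$ would tend weakly to zero in $L^{4/3}$. Therefore
$$\varepsilon r\to0,\qquad \frac{cr}{(r+|x|)^2}\le|U|\le\frac{Cr}{|x|^2},\qquad |\nabla U|\le\frac{Cr}{|x|^3}.\tag{18}$$

Fix a cutoff $0\le\eta\le1$ that vanishes on $B_1$ and equals $1$ outside $B_2$. By (12),
$$D_J(u)\ge D_J(v)+(1-C\varepsilon)D_0(\hat u)-C\varepsilon^4\int\eta^2u^2.$$
By (B), applied to $\eta u$,
$$\int Ru^2\ge\int R(1-\eta^2)v^2+\kappa\varepsilon^2\int\eta^2u^2-C_0\varepsilon^2D_0(\eta u).$$
By (12), (18) and the Sobolev inequality,
$$D_0(\eta u)\le D_0(\eta v)+D_0(\hat u)\le C(r^2+\|w\|^2)+D_0(\hat u).$$
Set
$$Q=D_J(v)+\int R(1-\eta^2)v^2.$$
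Combine the three inequalities, and apply (11) to $\hat u$, using $\hat u^2\le\eta^2u^2$ and $\delta=o(\varepsilon)$. For small $\varepsilon$ the result is
$$E_J(u)\ge Q+\tfrac12Y_*\|\hat u\|_4^2+\tfrac\kappa2\varepsilon^2\int\eta^2u^2-C\varepsilon^2(r^2+\|w\|^2).\tag{19}$$

### Step 3. The loss is $O(\varepsilon^2r^2)$

The homogeneous dimension is four, so (13) and (18) give
$$\int|b|^2|\nabla U|^2\le C\varepsilon^2r^2\int\min(1,|x|)^4|x|^{-6}\le C\varepsilon^2r^2.$$
For the bilinear form $G$ of (8), it follows that
$$|G(w,w)|\le C\varepsilon\|w\|^2,\qquad |G(U,w)|\le C\varepsilon r\|w\|.$$
Using (3) and integrating by parts twice, we also get
$$G(U,U)=16\operatorname{Re}\int\bar b(ZU)^2+O(\varepsilon^2r^2)=-\int\ell(b)U^2+O(\varepsilon^2r^2).\tag{20}$$

On $B_2$ we have $|R|\le C\varepsilon^2$, and $|S(b)|\le C\varepsilon^2|x|^2$ by (6) and (13). By (18), $\|U\|_{L^{4/3}(B_2)}\le Cr$ and $\int_{B_2}|x|^2U^2\le Cr^2$. Hence
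$$\int R(1-\eta^2)v^2=\int\ell(b)(1-\eta^2)U^2+O\big(\varepsilon^2r^2+\varepsilon^2\|w\|^2\big).\tag{21}$$

The terms containing $\ell(b)$ in (20) and (21) add up to $-\int\ell(b)\eta^2U^2$. This is $O(\varepsilon^2r^2)$ by (14) and (18). Using (17) and Young's inequality, we conclude that
$$Q\ge Y_*\|v\|_4^2+\tfrac12c_1\|w\|^2-C\varepsilon^2r^2.\tag{22}$$

Since $1-\chi^4\le2\hat\chi^2$, (16) gives
$$1-\|v\|_4^2\le\int(1-\chi^4)u^4\le2\|\hat u\|_4^2\,\|u\|_{L^4(M\setminus B_L)}^2=o(1)\|\hat u\|_4^2.$$
Insert this and (22) in (19). For small $\varepsilon$ and a constant $C_1$,
$$0\ge E_J(u)-Y_*\ge\tfrac14c_1\|w\|^2-C_1\varepsilon^2r^2+\tfrac\kappa2\varepsilon^2\int\eta^2u^2.\tag{23}$$

### Step 4. The gain from the tail

Fix $K>2$ and let $A=\{2(1+r)\le|x|\le K(1+r)\}$. For small $\varepsilon$ we have $A\subset B_L$, so $\eta u=v$ on $A$. By (18) and the Hölder and Sobolev inequalities,
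$$\int\eta^2u^2\ge\tfrac12\int_AU^2-\int_Aw^2\ge c_2r^2\log(K/2)-CK^2(1+r)^2\|w\|^2.$$
Neither $c_2>0$ nor $C_1$ depends on $K$. Choose $K$ with $\frac\kappa2c_2\log(K/2)\ge C_1+1$. Since $\varepsilon(1+r)\to0$, inequality (23) becomes
$$0\ge\big(\tfrac14c_1-o(1)\big)\|w\|^2+\varepsilon^2r^2>0.$$
This contradiction proves Theorem 1. ∎

## 5. Proof of Theorem 2

We return to a fixed contact form $\theta$.

**Lemma 6.** *Let $J\in\mathcal J$, and let $\phi$ be a smooth real function with compact support in a Darboux chart for $\theta$. For either sign there are $J_\delta\in\mathcal J$ such that, uniformly as $\delta\to0$,*
$$J_\delta\to J,\qquad R_{J_\delta,\theta}\to R_{J,\theta}\pm\phi^2.$$

*Proof.* We use a two-scale expansion, as in periodic homogenization. Let $W$ be a unit frame for $J$ in the chart, with $m,n$ as in (4). Let $x$ range over a relatively compact neighbourhood of $\operatorname{supp}\phi$.

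Let $W_x$ be the left-invariant field obtained by freezing at $x$ the coefficients of $W$ in the basis $Z,\bar Z$. It acts on a second variable $y\in\mathbb H$. Put $\ell_x(b)=-2\operatorname{Re}(\bar W_x^2b)$. There is an $SL_2(\mathbb R)$ automorphism $A_x$ of $\mathbb H$, smooth in $x$, that carries $W_x$ to $Z$.

Choose a lattice $\Gamma\subset\mathbb H$ so sparse that, for each $x$, the $\Gamma$-translates of $A_x^{-1}(B_1)$ are disjoint. On the compact quotient $\mathcal N=\Gamma\backslash\mathbb H$ define
$$b_1(x,y)=\phi(x)\operatorname{vol}(\mathcal N)^{1/2}\sum_{\gamma\in\Gamma}\beta_\pm\big(A_x(\gamma y)\big).$$
By Lemma 3, $\ell_x(b_1)=0$, and $\operatorname{Im}(\bar b_1T_yb_1)$ has $y$-mean $\pm\phi(x)^2$.

For a smooth function $b_2(x,y)$ to be chosen, let $J_\delta$ have unit frame
$$W'=aW+b\bar W,\qquad b=(\delta b_1+\delta^2b_2)(x,\delta^{-1}\cdot x),\qquad a=\sqrt{1+|b|^2}.$$
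The quantities in (4) for this frame are
$$m'=am+\bar b\bar m+W\bar b+\bar Wa,\qquad n'=n-\operatorname{Im}(\bar b_1T_yb_1)+O(\delta).$$
Thus
$$m'W'=mW+(W\bar b)W+\delta V+\delta^2V_\delta,$$
where
$$V=\big(\bar b_1\bar m+\tfrac12\bar W_x|b_1|^2\big)W+(m+W_x\bar b_1)\,b_1\bar W,$$
and $V_\delta$ is horizontal, with coefficients bounded in $C^1$ as functions of $(x,y)$.

On functions of $(x,\delta^{-1}\cdot x)$, the field $W$ acts as $\delta^{-1}W_x$ plus a derivative in $x$. So (4) yields
$$R_{J_\delta,\theta}=R_{J,\theta}+\delta^{-1}\ell_x(b_1)+\ell_x(b_2)+\operatorname{Im}(\bar b_1T_yb_1)+e(x,y)+O(\delta).$$
Here $e$ is smooth, independent of $b_2$, and zero for $x\notin\operatorname{supp}\phi$. It is a sum of $y$-derivatives along left-invariant fields, so its $y$-mean is zero. It remains to solve
$$\ell_x(b_2)=g:=\pm\phi^2-\operatorname{Im}(\bar b_1T_yb_1)-e,$$
where $g$ has $y$-mean zero.

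Set $b_2=W_x^2h$ with $h$ real, and let $\Delta_x=W_x\bar W_x+\bar W_xW_x$. By (9), the equation becomes
$$(\Delta_x^2-3T_y^2)h=-2g.$$
This operator preserves the finite-dimensional eigenspaces of the sub-Laplacian $\Delta_x$ on $\mathcal N$, and on each it is bounded below by $\Delta_x^2$. So there is a unique mean-zero solution, and
$$\|\Delta_x^{k+2}h\|_2\le2\|\Delta_x^kg\|_2\qquad(k\ge0).$$
The subelliptic estimates for $\Delta_x$ are locally uniform in $x$. Applied to $h$ and to its difference quotients in $x$, they show that $h$ is smooth in $(x,y)$. By uniqueness, $h$ vanishes for $x\notin\operatorname{supp}\phi$. Hence $J_\delta$ extends by $J$ to all of $M$. ∎

**Proof of (a).** Take a finite partition $\sum\chi_j^2=1$ subordinate to Darboux charts, and a constant $K>\max|f-R_{J_0,\theta}|$. Then
$$f-R_{J_0,\theta}=\sum_j\Big(\chi_j\sqrt{K+f-R_{J_0,\theta}}\Big)^2-\sum_j\big(\chi_j\sqrt K\big)^2.$$
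Apply Lemma 6 successively, once for each term. ∎

**Proof of (c).** The coefficient of $J$ relative to $J_0$ is a section of a Hermitian line bundle. Shrink $\mathcal U$ to a $C^0$-ball of such sections. Any two of its elements are then joined by a smooth path in $\mathcal U$. The function $Y$ is continuous along such paths, because
$$|E_{J'}(u)-E_J(u)|\le o(1)\big(E_J(u)+C\|u\|_4^2\big)\qquad\text{as }J'\to J\text{ in }C^2.$$
By Theorem 1, $Y$ takes the value $Y_*$ on $\mathcal U$. By (a), with $f$ a large negative constant and test function $u=1$, it is unbounded below on $\mathcal U$. The intermediate value theorem finishes the proof. ∎

**Proof of (b).** If $f\equiv0$, choose $J\in\mathcal U$ with $Y(J)=0$ and take a minimizing contact form.

Suppose $f\not\equiv0$, and let $\Delta_b$ be the sub-Laplacian of $(J_0,\theta)$. We first show that $-4\Delta_b-2cf$ is invertible for some $c>0$. For small $c$, only its lowest eigenvalue can vanish. Suppose it vanishes at two values $0<c<c'$, and let $\varphi$ be the eigenfunction for $c$. Then
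$$D_{J_0}(\varphi)\ge2c'\int f\varphi^2=\frac{c'}{c}D_{J_0}(\varphi).$$
So $\varphi$ is constant and $f\equiv0$, a contradiction. After replacing $\theta$ by a constant multiple, we may therefore assume that $-4\Delta_b-2f$ is invertible.

Consider
$$\mathcal F(J,V,u)=-4\Delta_b^Ju+Vu-fu_+^3\in(S^{1,2})^*,$$
defined weakly for continuous $J$ and $V$, and $u\in S^{1,2}$. It is a $C^1$ map when $J$ and $V$ carry the $C^0$ topology. It vanishes at $(J_0,f,1)$, where its $u$-derivative is $-4\Delta_b-2f$.

By (a), there are $J\in\mathcal U$ with $(J,R_{J,\theta})$ arbitrarily $C^0$-close to $(J_0,f)$. The implicit function theorem gives solutions of $\mathcal F(J,R_{J,\theta},u)=0$ with $u$ arbitrarily close to $1$ in $S^{1,2}$. Testing the equation with $u_-$ gives
$$c\|u_-\|_4^2\le D_J(u_-)+\|u_-\|_2^2\le C\operatorname{vol}\{u<0\}^{1/2}\|u_-\|_4^2.$$
The volume on the right can be made arbitrarily small, so $u_-=0$. By the regularity result of Section 2.1, $u$ is smooth and positive. Then $\theta'=u^2\theta$ satisfies $R_{J,\theta'}=f$. ∎
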